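\documentclass[11pt,oneside]{book}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\vf}{\mathfrak{v}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
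\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nntheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Exotic invertible spectra for Morava stabilizer groups\\
without finite $p$-subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Introduction}

\section*{The exotic Picard group}

Fix a prime $p$ and a positive integer $n$, and write $\Oc_n$ for the maximal order in the central division algebra of invariant $1/n$ over $\Q_p$. The Morava stabilizer group and its extended version are
\[
\Sb_n=\Oc_n^\times \qquad\text{and}\qquad
\G_n=\Sb_n\rtimes \mathrm{Gal}(\F_{p^n}/\F_p).
\]
The second is the group $\G_n(1)$ of \cite{bujard}. It acts on the Lubin--Tate spectrum $E$ of the Honda formal group law of height $n$, and therefore on the Morava module $E_*^\vee X=\pi_*L_{K(n)}(E\wedge X)$ of any spectrum $X$.

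Hopkins' Picard group $\Pic_n$ consists of the $K(n)$-local spectra which are invertible under the localized smash product, up to equivalence. Its \emph{exotic} part is
\[
\kappa_n=\{X\in\Pic_n\mid E_*^\vee X\cong E_*\text{ as Morava modules}\}.
\]
This group vanishes precisely when the $K(n)$-local sphere is characterized by its Morava module. We study for which $n$ and $p$ that happens.

\section*{Motivation}

Hopkins, Mahowald and Sadofsky \cite{hms} showed that
\[
\kappa_n=0\qquad\text{if}\quad 2p-2\geq n^2\quad\text{and}\quad p-1\nmid n .
\]
The algebraic part of $\Pic_n$ has since been determined at all heights by Barthel, Schlank, Stapleton and Weinstein \cite{bssw}. Much less is known about $\kappa_n$ for primes below this bound. The group has been computed for $(n,p)=(1,2)$ in \cite{hms}, for $(2,3)$ in \cite{ghmr} and for $(2,2)$ in \cite{bbghps}. It is non-zero for $p=2$ by \cite{hls} and for $n=p-1$ by \cite{bghs}. Upper bounds and conditional vanishing results are given in \cite{blllsz} and \cite{cz}.

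In all of these non-vanishing results $p-1$ divides $n$. This is exactly the condition under which $\Sb_n$ has non-trivial finite $p$-subgroups, whose classification is the subject of \cite{hewett} and \cite{bujard}. Moreover, in each case an exotic element is detected by the spectrum $E^{hF}$ for some finite subgroup $F$. To our knowledge, no exotic element has been found with $p-1\nmid n$.

Two very different pictures are compatible with this evidence. Exotic invertible spectra might require finite $p$-subgroups, in which case they would occur only for $p\leq n+1$. Or the quadratic bound of \cite{hms} might be essentially sharp. We show that the second picture is the correct one.

\section*{Overview}

Let $a(n,p)$ be the number of ways of writing $2p-2$ as a sum of distinct elements of $\{1,3,5,\ldots,2n-3\}$. Our main result is theorem \ref{main}, together with corollary \ref{count}.

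\begin{nntheorem}
If $p>n+1$, then $\kappa_n$ contains a subgroup isomorphic to $(\Z/p)^{a(n,p)}$. In particular:
\begin{enumerate}
\item $\kappa_n\neq0$ for every prime $p>n+1$ such that $2p-2\leq(n-1)^2$;
\item the largest prime at which $\kappa_n\neq0$ is asymptotic to $n^2/2$;
\item for each $n\geq11$ there is a prime $p>n+1$ at which $\kappa_n$ has rank at least $2^{\lfloor(n-1)/10\rfloor}$.
\end{enumerate}
\end{nntheorem}

For $p>n+1$ all finite subgroups of $\G_n$ have order prime to $p$, and none of these elements is detected by a spectrum $E^{hF}$ with $F$ finite. The first new case is $n=5$, $p=7$. The theorem is a lower bound: it does not compute $\kappa_n$, and it says nothing when $p\leq n+1$ or $(n-1)^2<2p-2<n^2$.

In chapter 1 we study the graded Lie algebra of the $p$-Sylow subgroup of $\Sb_n$. The relevant part of its cohomology is an exterior algebra on classes of degrees $1,3,\ldots,2n-1$. The key point is that the last generator factors as the product of an explicit class of degree $2n-2$ and a class of degree $1$, both with twisted coefficients.

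In chapter 2 we transfer this factorization to the group, and we relate the class of degree $1$ to $\alpha_1\in H^1(\G_n;E_{2p-2})$. This gives:

\begin{nntheorem}
If $n\geq2$ and $p>n+1$, the image of multiplication by $\alpha_1$,
\[
H^d(\G_n;\Z_p)\longrightarrow H^{d+1}(\G_n;E_{2p-2}),
\]
has $\F_p$-dimension at least the coefficient of $z^d$ in $\prod_{i=1}^{n-1}(1+z^{2i-1})$.
\end{nntheorem}

In chapter 3 we realize these products, for $d=2p-2$, as invariants of invertible spectra. The spectra are obtained by twisting the action of $\G_n$ on $E$ by the $J$-homomorphism. The results quoted from the literature are stated in the appendix.

Several ingredients are due to others. The ring $H^*(\Sb_n;\F_p)$ was computed for $p\gg n$ by Kang and Salch \cite{ks}, and for $p>n+1$ by Dotto and Le Hung \cite{dlh}. The reduction to the flag variety in section 1.3 is the idea of \cite{dlh}. We repeat the computation because we need specific generators. Twisting $E$ by representation spheres is a construction of \cite{bghs} and \cite{bbghps}. The element of $\kappa_2$ at $p=3$ which finite subgroups do not detect, found in \cite{ghmr}, is the closest precedent for the elements built here.

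\chapter{The graded Lie algebra of $S_n$}

For the rest of the text we assume $n\geq2$ and $p>n+1$; in particular $p\geq5$. We put $\F=\F_{p^n}$, we let $\W$ be its ring of Witt vectors, and we let $\sigma$ be the Frobenius. The cohomology of a profinite group is always continuous.

\section{The structure of $\Oc_n$ and its weights}

We have $\Oc_n=\W\langle S\rangle/(S^n=p,\ Sw=\sigma(w)S)$ and
\[
\Sb_n=S_n\rtimes\mu,\qquad\text{where}\quad S_n=1+S\Oc_n\quad\text{and}\quad\mu=\mu_{p^n-1}\subseteq\W^\times .
\]
The index $n(p^n-1)$ of $S_n$ in $\G_n$ is prime to $p$.

The elements $\eps_i=S^{n-i}$, for $1\leq i\leq n$, form a basis of $\Oc_n$ as a right $\W$-module. Left multiplication is given by
\[
w\eps_i=\eps_i\sigma^i(w),\qquad S\eps_i=\eps_{i-1}\quad(i>1),\qquad S\eps_1=p\eps_n .
\]
It identifies $\Oc_n\otimes_{\Z_p}\W$ with the ring $\Ac\subseteq M_n(\W)$ of matrices which are upper triangular modulo $p$. Define the nilpotent $\F$-algebra
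\[
\Lf=S\Ac/pS\Ac .
\]
Put $\ell(i,j)=0$ if $i<j$ and $\ell(i,j)=1$ if $i\geq j$. A basis of $\Lf$ is given by the classes $e_{ij}$ of $p^{\ell(i,j)}E_{ij}$, where the $E_{ij}$ are the elementary matrices. We have
\[
e_{ij}e_{jk}=e_{ik}\qquad\text{if}\quad\ell(i,j)+\ell(j,k)=\ell(i,k),
\]
and all other products of basis elements vanish.

Let $G=GL_n$ over $\F$, let $B=T\ltimes N$ be its upper triangular Borel subgroup, and let $\gf,\bfr,\nf$ be the Lie algebras of $G,B,N$. As a Lie algebra,
\[
\Lf=\nf\ltimes(\gf/\nf),\qquad\text{with }\gf/\nf\text{ an abelian ideal.}
\]
Let $\U=1+\Lf$, a unipotent algebraic group over $\F$. Reduction modulo $pS\Ac$ gives a homomorphism $S_n\to\U(\F)$. The module
\[
V=\Oc_n/p=\F\eps_1\oplus\cdots\oplus\F\eps_n
\]
is a representation of $\U$, through the standard representation of its quotient $N$. The vector $\eps_1$ is $\U$-invariant.

\begin{notation}
Let $\chi_1,\ldots,\chi_n$ be the coordinate characters of $T$, written additively. We regard $\mu$ as a subgroup of $T(\F)$, with $\chi_i(w)=w^{p^i}$. Let $\omega_{ij}$ be the basis of $\Lf^*$ dual to $e_{ij}$. We say that $\omega_{ij}$ has
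\[
\textit{weight }\ \chi_j-\chi_i,\qquad\textit{level }\ \ell(i,j),\qquad\textit{depth }\ j-i+n\ell(i,j).
\]
The vector $\eps_i$ has weight $\chi_i$ and level $0$. Weight and level together describe an action of the torus $\widetilde T=T\times\G_m$ on $\Lf$, $\U$ and $V$, so they grade the corresponding cochain complexes. Depth is a linear function of weight and level. The depth of $\omega_{ij}$ lies between $1$ and $n$, and the filtration of $\Lf$ by depth is its filtration by powers of $S$.
\end{notation}

\begin{lemma}\label{weights}
\begin{enumerate}
\item Every weight $\sum m_i\chi_i$ of $\Lambda^*\Lf^*$ satisfies $|m_i|\leq n-1$ for all $i$.
\item If $|m_i|\leq p-2$ for all $i$ and $\sum m_i\chi_i$ is trivial on $\mu$, then all the $m_i$ vanish.
\end{enumerate}
Consequently $(\Lambda^*\Lf^*)^\mu=(\Lambda^*\Lf^*)^T$, and the weights $\chi_i-\chi_j$ with $i\neq j$ restrict to distinct non-trivial characters of $\mu$.
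\end{lemma}

\begin{proof}
Exactly $n-1$ of the basis forms involve $\chi_i$ with coefficient $+1$, and exactly $n-1$ involve it with coefficient $-1$. This gives the first assertion.

For the second, the integer $m_n+m_1p+\cdots+m_{n-1}p^{n-1}$ is divisible by $p^n-1$ and is smaller than $p^n-1$ in absolute value. It is therefore zero, and repeated reduction modulo $p$ shows that each $m_i$ is zero. The consequences follow because $n-1\leq p-2$ and $2\leq p-2$.
\end{proof}

\section{Comparison with algebraic groups}

Let $\vf$ be either $\nf$ or $\Lf$, and let $M$ be a finite dimensional representation of the algebraic group $\widetilde T\ltimes(1+\vf)$. Restriction to the Lie algebra is a $\widetilde T$-equivariant map
\[
\partial:H^*(1+\vf;M)\longrightarrow H^*(\vf;M),
\]
where the source is algebraic group cohomology. It is compatible with cup products. The next argument uses a spectral sequence of Friedlander and Parshall \cite{fp}.

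\begin{lemma}\label{compare}
Let $\lambda$ be a character of $\widetilde T$. Suppose that $\lambda$ is not of the form $\lambda'+p\nu$, with $\lambda'$ a character occurring in $\Lambda^*\vf^*\otimes M$ and $\nu$ a non-empty sum of characters occurring in $\vf^*$. Then $\partial$ is bijective on $\lambda$-eigenspaces.
\end{lemma}

\begin{proof}
Filter the normalized Hochschild complex of $1+\vf$ by the order of vanishing of cochains at the identity. Filter the Chevalley--Eilenberg complex $\Lambda^*\vf^*\otimes M$ by cohomological degree. The map $\partial$ antisymmetrizes the multilinear part of a cochain, so it respects the filtrations.

The first graded complex is that of the vector group $\vf$ acting trivially on $M$. The second has zero differential. By theorem \ref{A-alg}.1, the map of $E_1$-terms is the projection
\[
\Lambda\Big(\bigoplus_{r\geq0}\vf^{*(r)}\Big)\otimes
\mathrm{Sym}\Big(\bigoplus_{r\geq1}\vf^{*(r)}\Big)\otimes M
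\longrightarrow\Lambda(\vf^*)\otimes M .
\]
Every character in its kernel has the form $\lambda'+p\nu$, so this map is bijective on $\lambda$-eigenspaces. Since each $\omega_{ij}$ has positive depth, the $\lambda$-eigenspaces of both complexes are finite dimensional, and the spectral sequences converge.
\end{proof}

\begin{corollary}\label{cases}
The map $\partial$ is bijective in the following cases:
\begin{enumerate}
\item $\vf=\nf$ and $M=\Lambda^j(\gf/\bfr)^*$, in weight $0$;
\item $\vf=\Lf$ and $M=\F$, in weight $0$ and any level less than $p$;
\item $\vf=\Lf$ and $M=V^*$, in weight $-\chi_1$ and any level less than $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose $\lambda=\lambda'+p\nu$. In each case, lemma \ref{weights}.1 shows that all coordinates of the weight of $\lambda-\lambda'$ have absolute value at most $n<p$. Hence $\nu$ has weight zero.

A non-empty sum of weights of $\nf^*$ is never zero, which settles the first case. In the other two cases, $\nu$ must for the same reason involve some $\omega_{ij}$ of level $1$. Then $\lambda$ has level at least $p$, contrary to assumption.
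\end{proof}

\section{The cohomology in weight zero}

The $e_{ii}$ span the central subalgebra $\bfr/\nf$ of $\Lf$, with quotient
\[
\overline\Lf=\nf\ltimes(\gf/\bfr).
\]
The coboundaries
\[
y_i:=d\omega_{ii}=-\sum_{j\neq i}\omega_{ij}\omega_{ji}
\]
in $\Lambda^*\Lf^*$ are cocycles of $\overline\Lf$, of weight $0$ and level $1$. The form $y_1$ is a sum of $n-1$ commuting terms of square zero. Therefore, at the level of cochains,
\begin{equation}\label{nil}
y_1^n=0\qquad\text{and}\qquad\omega_{1j}\,y_1^{n-1}=0\quad\text{for } j>1 .
\end{equation}
Let $R=\F[X_1,\ldots,X_n]$, with elementary symmetric polynomials $c_1,\ldots,c_n$.

\begin{proposition}\label{flag}
The assignment $X_i\mapsto y_i$ induces a ring isomorphism
\[
R/(c_1,\ldots,c_n)\cong H^*(\overline\Lf;\F)^T .
\]
\end{proposition}

\begin{proof}
Since $\gf/\bfr$ is an abelian ideal, the cochain complex of $\overline\Lf$ is $\bigoplus_jC^*(\nf;\Lambda^j(\gf/\bfr)^*)$. Corollary \ref{cases}.1 gives
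\[
H^i(\nf;\Lambda^j(\gf/\bfr)^*)^T\cong H^i(N;\Lambda^j(\gf/\bfr)^*)^T=H^i(B;\Lambda^j(\gf/\bfr)^*).
\]
The homogeneous bundle on $G/B$ associated to $\Lambda^j(\gf/\bfr)^*$ is $\Omega^j$. By theorem \ref{A-alg}.3, the cohomology of $\Omega^j$ is spanned by products of Chern classes of equivariant line bundles, so $G$ acts trivially on it. The spectral sequence of theorem \ref{A-alg}.2 therefore collapses, and the last group is $H^i(G/B;\Omega^j)$. These isomorphisms respect products, up to the usual signs depending only on degrees.

The Atiyah sequence of the $T$-torsor $G/N\to G/B$ is the sequence of homogeneous bundles associated to
\[
0\longrightarrow\bfr/\nf\longrightarrow\gf/\nf\longrightarrow\gf/\bfr\longrightarrow0 .
\]
The $i$-th component of the class of this extension in $H^1(\nf;(\gf/\bfr)^*\otimes\bfr/\nf)$ is $d\omega_{ii}$. Up to a common sign, the $y_i$ thus correspond to the first Chern classes of the tautological line bundles. The result follows from theorem \ref{A-alg}.3.
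\end{proof}

\begin{proposition}\label{exterior}
The ring $H^*(\Lf;\F)^T$ is an exterior algebra on classes $\xi_1,\ldots,\xi_n$, where $\xi_i$ has degree $2i-1$ and level $i$. One may take
\[
\xi_n=\omega_{11}\,y_1^{n-1}.
\]
\end{proposition}

\begin{proof}
Put $r_i=c_i$ for $i<n$ and $r_n=X_1^n$. As $X_1$ is a root of $\prod_j(X-X_j)$, the $r_i$ generate the same ideal as the $c_i$. They form a regular sequence. Write $r_i=\sum_ja_{ij}X_j$ with $a_{ij}$ homogeneous of degree $i-1$, choosing $a_{n1}=X_1^{n-1}$ and $a_{nj}=0$ for $j>1$.

By proposition \ref{flag} there is a cochain $b_i$ of $\overline\Lf$, of weight $0$ and level $i$, with $db_i=-r_i(y)$. By (\ref{nil}) we may take $b_n=0$. Then
\[
\xi_i=\sum_ja_{ij}(y)\,\omega_{jj}+b_i
\]
is a cocycle of $\Lf$ with the stated degree and level.

Now filter
\[
C^*(\Lf)^T=C^*(\overline\Lf)^T\otimes\Lambda(\omega_{11},\ldots,\omega_{nn})
\]
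by the number of factors $\omega_{jj}$. The first term of the spectral sequence is the Koszul complex of $R/(r_1,\ldots,r_n)$ on $X_1,\ldots,X_n$. Its homology is $\mathrm{Tor}^R(R/(r_1,\ldots,r_n),\F)$. For a regular sequence, this is the exterior algebra on the classes of $\sum_ja_{ij}\omega_{jj}$ (see \cite{tate}). These generators are the leading terms of the cocycles $\xi_i$. Hence there are no further differentials, and the square-free monomials in the $\xi_i$ form a basis of $H^*(\Lf;\F)^T$.
\end{proof}

\begin{notation}
Because $i\leq n<p$, corollary \ref{cases}.2 provides a unique class
\[
\tilde\xi_i\in H^{2i-1}(\U;\F)
\]
of weight $0$ and level $i$ such that $\partial\tilde\xi_i=\xi_i$.
\end{notation}

\section{A factorization of the last generator}

Define $\varphi:\U\to V$ by taking the first column,
\[
\varphi(1+x)=\sum_{i=1}^n\omega_{i1}(x)\,\eps_i .
\]
The multiplication table of $\Lf$ gives $\omega_{i1}(xx')=\sum_{j>i}\omega_{ij}(x)\omega_{j1}(x')$. This says that $\varphi(gg')=\varphi(g)+g\varphi(g')$. So $\varphi$ defines a class in $H^1(\U;V)$, of weight $\chi_1$ and level $1$. We write $\langle-,-\rangle$ for the cup product followed by the evaluation $V^*\otimes V\to\F$.

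\begin{proposition}\label{factor}
There is a class $\theta\in H^{2n-2}(\U;V^*)$ such that, in $H^*(\U;\F)$,
\[
\langle\theta,\varphi\rangle=\pm\tilde\xi_n\qquad\text{and}\qquad\langle\theta,\eps_1\rangle=0 .
\]
\end{proposition}

\begin{proof}
Consider the Lie algebra cochain $y_1^{n-1}\otimes\eps_1^*$. We have $dy_1=0$, and $d\eps_1^*$ is a linear combination of the terms $\omega_{1j}\otimes\eps_j^*$ with $j>1$. By (\ref{nil}), our cochain is therefore a cocycle. It has weight $-\chi_1$ and level $n-1$. By corollary \ref{cases}.3, its class is $\partial\theta$ for some $\theta$ of the same weight and level.

The classes $\langle\theta,\varphi\rangle$ and $\langle\theta,\eps_1\rangle$ have weight $0$ and levels $n$ and $n-1$. By corollary \ref{cases}.2 they are determined by their images under $\partial$. Up to sign, these images are represented by
\[
y_1^{n-1}\omega_{11}=\xi_n\qquad\text{and}\qquad y_1^{n-1}=d(\omega_{11}y_1^{n-2}).\qedhere
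\]
\end{proof}

\chapter{On the cohomology of $\G_n$}

Pulling back cochains along $S_n\to\U(\F)$ defines maps
\[
\rho:H^*(\U;M)\longrightarrow H^*(S_n;M).
\]
They are $\mu$-equivariant and compatible with cup products. We put $x_{2i-1}=\rho(\tilde\xi_i)$.

\section{Trivial coefficients}

The spectral sequence in the next statement is well known; see \cite{sorensen}. We need its relation with $\rho$ and $\partial$.

\begin{proposition}\label{ss}
There is a convergent $\mu$-equivariant spectral sequence
\[
E_1=H^*(\Lf;\F)\Longrightarrow H^*(S_n;\F).
\]
If $z\in H^*(\U;\F)$ is homogeneous for the depth, then $\partial z$ is a permanent cycle, and the filtered class it represents is $\rho z$.
\end{proposition}

\begin{proof}
For $g\in S_n$, let $h(g)$ be the $S$-adic valuation of $g-1$. Since $1/n>1/(p-1)$, the function $h/n$ is a $p$-valuation in the sense of Lazard. The graded Lie algebra of $S_n$ is $\bigoplus_{i\geq1}S^i\Oc_n/S^{i+1}\Oc_n$ with the commutator bracket, and the $p$-th power map acts on it as multiplication by $p$. By theorem \ref{A-laz}.1,
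\[
\gr\F[[S_n]]\cong U(\Lf),
\]
where $\Lf$ is graded by depth. If $g=1+x$, the symbol of $g-1$ in degree $h(g)$ is the component of depth $h(g)$ of the image of $x$ in $\Lf$.

Give the continuous cochains of $S_n$ the dual filtration, which is increasing, exhaustive and bounded below. The graded complex is the cobar complex computing $\mathrm{Ext}^*_{U(\Lf)}(\F,\F)=H^*(\Lf;\F)$. This yields the spectral sequence.

The coordinate ring $\F[\U]$ is a Hopf algebra graded by depth. Evaluation at group elements is a ring homomorphism
\[
\F[[S_n]]\longrightarrow\prod_{d\geq0}(\F[\U]_d)^* .
\]
It sends $g-1$ to a series with no terms of depth less than $h(g)$. The term of depth $h(g)$ is the tangent vector given by the symbol above. So this homomorphism is filtered, and its associated graded is the canonical map from $U(\Lf)$ to the distribution algebra of $\U$. Dually, $\rho$ is a filtered map of cochain complexes which induces $\partial$ on $E_1$-terms.
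\end{proof}

In particular $H^s(S_n;\F)=0$ for $s>n^2$, so that $\G_n$ has $p$-cohomological dimension at most $n^2$.

\begin{theorem}\label{trivial}
The groups $H^*(\G_n;\Z_p)$ are finitely generated and torsion free, and restriction induces an isomorphism
\[
H^*(\G_n;\Z_p)\otimes_{\Z_p}\F\cong H^*(S_n;\F)^\mu=\Lambda(x_1,x_3,\ldots,x_{2n-1}).
\]
\end{theorem}

\begin{proof}
Take $\mu$-invariants in proposition \ref{ss}. By lemma \ref{weights} and proposition \ref{exterior}, the $E_1$-term becomes $\Lambda(\xi_1,\ldots,\xi_n)$. Every monomial is the image under $\partial$ of a homogeneous class, so all differentials vanish. Hence $H^*(S_n;\F)^\mu$ is the stated exterior algebra, of total dimension $2^n$.

As $S_n$ has index prime to $p$, restriction embeds $H^*(\G_n;\F_p)\otimes\F$ into this algebra. On the other hand $H^*(\G_n;\Q_p)$ has total dimension $2^n$, by theorem \ref{A-laz}.2. Therefore
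\[
2^n=\dim H^*(\G_n;\Q_p)\leq\dim H^*(\G_n;\F_p)\leq2^n .
\]
So the embedding is an isomorphism, and the universal coefficient theorem shows that there is no torsion.
\end{proof}

\section{The class $\alpha_1$ to first order}

Write $E_*=\W[[u_1,\ldots,u_{n-1}]][u^{\pm1}]$ with $u\in E_{-2}$, let $\mf$ be the maximal ideal of $E_0$, and put $u_n=1$. For $g=\sum_ja_jS^j$ with $a_j\in\W$, left multiplication on $V$ is given by
\[
g\eps_i=\sum_{j=1}^i\eps_j\,\sigma^j(a_{i-j}).
\]
Comparing with theorem \ref{A-E}.1, we see that $uu_i\mapsto\eps_i$ is an isomorphism of $\Sb_n$-modules
\[
E_{-2}/(p,\mf^2)\cong V .
\]
For $g\in S_n$ we have $gu/u\equiv1$ modulo $\mf$. Hence $u^p$ is $S_n$-invariant modulo $(p,\mf^2)$, while $\mu$ acts on it through $\chi_1$. Multiplication by $u^p$ therefore defines an $S_n$-equivariant map
\[
E_{2p-2}\longrightarrow E_{-2}/(p,\mf^2)\cong V .
\]
We let $\bar\alpha\in H^1(S_n;V)$ be the image of $\alpha_1\in H^1(\G_n;E_{2p-2})$. It lies in the $\chi_1$-eigenspace of $\mu$.

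\begin{proposition}\label{alpha}
There are $c\in\F^\times$ and $c'\in\F$ such that
\[
\bar\alpha=c\,\rho(\varphi)+c'\,x_1\eps_1 .
\]
\end{proposition}

\begin{proof}
The commutator subalgebra of $\Lf$ contains the differences $e_{ii}-e_{jj}$, as well as every $e_{ij}$ with $i\neq j$ of depth at least $2$. Hence $H^1(\Lf;\F)$ is spanned by
\[
\omega_{12},\ \omega_{23},\ \ldots,\ \omega_{n-1,n},\qquad\omega_{n1}\qquad\text{and}\qquad\sum_i\omega_{ii}.
\]
The module $V$ has an $\Sb_n$-stable filtration with quotients $\F\eps_1,\ldots,\F\eps_n$, where $\F\eps_1$ is a submodule and $\F\eps_n$ is a quotient. Let $H_i$ be the $\chi_1$-eigenspace of $\mu$ in $H^1(S_n;\F\eps_i)$. This is the eigenspace of $H^1(S_n;\F)$ for the weight $\chi_1-\chi_i$ of $\omega_{i1}$. By proposition \ref{ss} and lemma \ref{weights},
\[
H_1=\F x_1\eps_1,\qquad H_i=0\quad\text{for }1<i<n,\qquad\dim H_n\leq1 .
\]
It follows that a class in the $\chi_1$-eigenspace of $H^1(S_n;V)$ whose image in $H_n$ vanishes is a multiple of $x_1\eps_1$.

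The image of $\rho(\varphi)$ in $H_n$ is the homomorphism $\omega_{n1}$, which sends $1+aS+\cdots$ to the residue class of $a$. It is non-zero. The projection $V\to\F\eps_n$ corresponds to reduction modulo $\mf$, so the image of $\bar\alpha$ in $H_n$ is also non-zero, by theorem \ref{A-E}.2. Thus $\bar\alpha-c\rho(\varphi)$ has zero image in $H_n$ for some $c\neq0$.
\end{proof}

\section{Multiplication by $\alpha_1$}

\begin{theorem}\label{mult}
For every $d\geq0$, the subgroup $\alpha_1\cdot H^d(\G_n;\Z_p)$ of $H^{d+1}(\G_n;E_{2p-2})$ is an $\F_p$-vector space whose dimension is at least the coefficient of $z^d$ in $\prod_{i=1}^{n-1}(1+z^{2i-1})$.
\end{theorem}

\begin{proof}
Since $p\alpha_1=0$, multiplication by $\alpha_1$ factors through $H^d(\G_n;\Z_p)/p$. Let $K$ be the kernel of the resulting map.

Propositions \ref{factor} and \ref{alpha} give
\[
\langle\rho(\theta),\bar\alpha\rangle=\pm c\,x_{2n-1}\qquad\text{with }c\neq0 .
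\]
If $x\in K$, then $\bar\alpha x=0$ in $H^*(S_n;V)$. Pairing with $\rho(\theta)$ shows that $x_{2n-1}x=0$ in $H^*(S_n;\F)$. Under the isomorphism of theorem \ref{trivial}, the space $K\otimes\F$ therefore lies in the annihilator of $x_{2n-1}$, which is the ideal generated by $x_{2n-1}$. The codimension of $K$ is thus at least the dimension of the degree $d$ part of $\Lambda(x_1,\ldots,x_{2n-3})$.
\end{proof}

\chapter{On exotic invertible spectra}

Let $E^\bullet$ be the cosimplicial $\mathbb{E}_\infty$-ring with $E^s=L_{K(n)}E^{\wedge(s+1)}$. Truncations, spectra of units and completions of cosimplicial objects are formed degreewise. We write $C^\bullet(\G_n;M)$ for continuous cochains.

\section{Descent and a first invariant}

\begin{lemma}\label{sparse}
The group $H^s(\G_n;E_t)$ vanishes if $s>n^2$ or if $2p-2$ does not divide $t$. If $t\neq0$, it is killed by a power of $p$.
\end{lemma}

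\begin{proof}
The bound on $s$ was noted after proposition \ref{ss}, and $E_t=0$ for $t$ odd. A central element $z\in\Z_p^\times$ acts on $E_{2j}$ as multiplication by $z^{-j}$, and it acts trivially on cohomology. So $H^s(\G_n;E_{2j})$ is killed by $z^j-1$. Take for $z$ a primitive $(p-1)$-th root of unity, and then $1+p$.
\end{proof}

Define
\[
P^\bullet=\Sigma\,\tau_{\geq1}gl_1E^\bullet=\tau_{\geq2}\pic(E^\bullet).
\]
By theorem \ref{A-top}.1 we have $\pi_tP^\bullet=C^\bullet(\G_n;E_{t-1})$ for $t\geq2$. The spectral sequence
\[
H^s(\G_n;E_{t-1})\Longrightarrow\pi_{t-s}\Tot P^\bullet\qquad(t\geq2)
\]
converges, because it vanishes for $s>n^2$.

\begin{proposition}\label{inject}
The group $\pi_0\Tot P^\bullet$ is killed by a power of $p$, and it embeds into $\kappa_n$.
\end{proposition}

\begin{proof}
The first assertion follows from lemma \ref{sparse} and the spectral sequence. By theorem \ref{A-top}.2, the fibre sequence $P^\bullet\to\pic(E^\bullet)\to\tau_{\leq1}\pic(E^\bullet)$ gives an exact sequence
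\[
(\pi_0L_{K(n)}S^0)^\times\longrightarrow H^0(\G_n;E_0^\times)\longrightarrow\pi_0\Tot P^\bullet\longrightarrow\Pic_n\longrightarrow\pi_0\Tot\tau_{\leq1}\pic(E^\bullet).
\]
The first map is onto, since $H^0(\G_n;E_0^\times)=\Z_p^\times$ by theorem \ref{A-E}.3. So the third map is injective.

If $X$ lies in the kernel of the last map, then $E_*^\vee X$ is free on one generator of degree $0$, and this generator can be chosen so that the descent datum is trivial on homotopy groups. The generator is then $\G_n$-invariant, and $X$ belongs to $\kappa_n$.
\end{proof}

By lemma \ref{sparse}, the homotopy groups $E_t$ with $0<t<2p-2$ contribute nothing to the totalization. We can therefore define a homomorphism $e$ as the composite
\begin{align*}
\pi_0\Tot P^\bullet\ \cong\ \pi_0\Tot\Sigma\tau_{\geq2p-3}gl_1E^\bullet
&\longrightarrow\pi_0\Tot\Sigma\tau_{[2p-3,2p-2]}gl_1E^\bullet\\
&=H^{2p-1}(\G_n;E_{2p-2}).
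\end{align*}

\section{Twisting by the $J$-homomorphism}

For a spectrum $Z$, let $C^\bullet(Z)$ be the $p$-completion of the cosimplicial spectrum
\[
\colim_{H}\ \Map\big((\G_n/H)^\bullet,Z\big),
\]
where $H$ runs over the open normal subgroups of $\G_n$. If the homotopy groups of $Z$ are finitely generated, then
\[
\pi_tC^\bullet(Z)=C^\bullet(\G_n;\pi_tZ\otimes\Z_p),
\]
with trivial action on the coefficients. Put $A^\bullet=C^\bullet(S^0)$. By theorem \ref{A-top}.1, the unit maps $S^0\to E^{hH}$ induce a map of cosimplicial $\mathbb{E}_\infty$-rings
\[
A^\bullet\longrightarrow E^\bullet .
\]
The functor $gl_1$ commutes with finite products and filtered colimits, and the positive stable stems are finite. Hence $\tau_{\geq m}gl_1A^\bullet\simeq C^\bullet(\tau_{\geq m}gl_1S^0)$ for $m\geq1$.

\begin{proposition}\label{realize}
The image of $e$ contains $\alpha_1\cdot H^{2p-2}(\G_n;\Z_p)$.
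\end{proposition}

\begin{proof}
Let $x\in H^{2p-2}(\G_n;\Z_p)$, and put $Z=\tau_{\geq2p-2}ku$. We first lift $x$ to $K$-theory. The spectral sequence
\[
H^s(\G_n;\pi_{2j}Z\otimes\Z_p)\Longrightarrow\pi_{2j-s}\Tot C^\bullet(Z)
\]
converges, since it vanishes for $s>n^2$. The Adams operation $\psi^2$ acts on it, as multiplication by $2^j$ on the row of $\pi_{2j}$. The image of a differential between two rows is thus killed by $2^j-2^{j'}$ for some $j\neq j'$. By theorem \ref{trivial} the $E_2$-term is torsion free, so all differentials vanish. Hence $x$ is the leading term of an element $\tilde x\in\pi_0\Tot C^\bullet(Z)$.

The $J$-homomorphism of theorem \ref{A-top}.4 gives maps
\[
C^\bullet(Z)\longrightarrow\Sigma\tau_{\geq2p-3}gl_1A^\bullet\longrightarrow\Sigma\tau_{\geq2p-3}gl_1E^\bullet .
\]
Let $X\in\pi_0\Tot P^\bullet$ be the image of $\tilde x$. To compute $e(X)$, we truncate the units to the range $[2p-3,2p-2]$. By theorem \ref{A-top}.3 with $m=2p-3$, the second map then becomes the suspension of the additive map
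\[
f:\tau_{[2p-3,2p-2]}A^\bullet\longrightarrow\tau_{[2p-3,2p-2]}E^\bullet .
\]
The only homotopy group of the source is $C^\bullet(\G_n;\F_p)$, in degree $2p-3$. The only homotopy group of the target is $C^\bullet(\G_n;E_{2p-2})$, in degree $2p-2$. On totalizations, $f$ therefore induces maps
\[
f_*:H^s(\G_n;\F_p)\longrightarrow H^{s+1}(\G_n;E_{2p-2}).
\]
Since $J$ sends a generator of $\pi_{2p-2}ku$ to a $p$-primary generator of $\pi_{2p-3}S^0$, we have $e(X)=f_*(x\bmod p)$ up to a unit of $\F_p$.

It remains to identify $f_*$. The map $f$ is a map of $A^\bullet$-modules whose homotopy lies in two consecutive degrees, so it is a map of modules over $\tau_{\leq1}A^\bullet$. As $p$ is odd, the latter is the Eilenberg--Mac Lane ring on $C^\bullet(\G_n;\Z_p)$. Consequently $f_*$ is linear over $H^*(\G_n;\Z_p)$. By construction, $f_*(1)\in H^1(\G_n;E_{2p-2})$ is the class which detects the generator of $\pi_{2p-3}S^0_{(p)}$ in the descent spectral sequence. This class is $\alpha_1$, up to a unit. So $e(X)=\alpha_1x$, up to a unit of $\F_p$.
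\end{proof}

\begin{remark}
Informally, $X$ is the homotopy fixed point spectrum of $E\wedge S^{\tilde x}$, for a virtual bundle $\tilde x$ on the classifying space of $\G_n$. In \cite{bghs} and \cite{bbghps} this construction is applied to representations. Complex representations of finite quotients of $\G_n$ cannot produce our classes $x$: their Chern classes are torsion, and so vanish in $H^*(\G_n;\Z_p)$ by theorem \ref{trivial}.
\end{remark}

\section{Lower bounds for $\kappa_n$}

Recall that $a(n,p)$ is the coefficient of $z^{2p-2}$ in $\prod_{i=1}^{n-1}(1+z^{2i-1})$.

\begin{theorem}\label{main}
If $p>n+1$, then $\kappa_n$ contains a subgroup isomorphic to $(\Z/p)^{a(n,p)}$.
\end{theorem}

\begin{proof}
Put $a=a(n,p)$. By theorem \ref{mult} and proposition \ref{realize}, there are $a$ elements of $\pi_0\Tot P^\bullet$ whose images under $e$ generate a group isomorphic to $(\Z/p)^a$. By proposition \ref{inject}, these elements generate a finite abelian $p$-subgroup of $\kappa_n$. A finite abelian $p$-group which has $(\Z/p)^a$ as a quotient also has it as a subgroup.
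\end{proof}

The theorem holds trivially for $n=1$ as well, since $a(1,p)=0$.

\begin{lemma}\label{sums}
If $m\geq3$, every integer $N$ with $3\leq N\leq m^2$ and $N\neq m^2-2$ is a sum of distinct elements of $\{1,3,\ldots,2m-1\}$.
\end{lemma}

\begin{proof}
The integers $m^2$ and $m^2-1$ are obtained by using all the elements, or all but $1$. It remains to treat the interval $[3,m^2-3]$. The cases $m=3$ and $m=4$ are checked directly. If the claim holds for some $m\geq4$, adding the new element $2m+1$ gives the interval $[2m+4,(m+1)^2-3]$. As $2m+4\leq m^2-2$, the two intervals together cover $[3,(m+1)^2-3]$.
\end{proof}

\begin{corollary}\label{count}
\begin{enumerate}
\item If $p>n+1$ and $2p-2\leq(n-1)^2$, then $\kappa_n\neq0$.
\item The largest prime at which $\kappa_n\neq0$ is asymptotic to $n^2/2$ as $n\to\infty$.
\item For every $n\geq11$ there is a prime $p>n+1$ at which $\kappa_n$ contains $(\Z/p)^{a}$ with $a=2^{\lfloor(n-1)/10\rfloor}$.
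\end{enumerate}
\end{corollary}

\begin{proof}
Put $m=n-1$.

1) The hypotheses force $m\geq4$ and $2p-2\geq12$. The equality $2p-2=m^2-2$ is impossible, because twice an odd prime is not a square. So $a(n,p)\geq1$ by lemma \ref{sums}.

2) By \cite{hms}, $\kappa_n$ vanishes when $p>n+1$ and $2p-2\geq n^2$. By the prime number theorem, the largest prime satisfying $2p-2\leq(n-1)^2$ is asymptotic to $n^2/2$. We conclude by 1).

3) Bertrand's postulate provides a prime with $m^2/4\leq2p-2\leq m^2/2$. Since $m\geq10$, it satisfies $p>n+1$. Let $r=\lfloor m/10\rfloor$, and choose any subset of the $r$ largest elements of $\{1,3,\ldots,2m-1\}$. Its sum is at most $m^2/5$. The difference between $2p-2$ and this sum therefore lies in
\[
[m^2/20,\ m^2/2]\subseteq[3,\ (m-r)^2-3].
\]
By lemma \ref{sums}, it is a sum of distinct elements among the remaining $m-r$. Hence $a(n,p)\geq2^r$.
\end{proof}

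\begin{remark}
Let $F$ be a finite subgroup of $\G_n$. Since $p\nmid n$ and $p-1\nmid n$, the order of $F$ is prime to $p$, by \cite[Proposition 1.3]{bujard}. For $X\in\kappa_n$, an invariant generator of $E_0^\vee X$ therefore lifts to $\pi_0L_{K(n)}(E^{hF}\wedge X)$, and gives an equivalence
\[
L_{K(n)}(E^{hF}\wedge X)\simeq E^{hF}.
\]
So the spectra of theorem \ref{main} are distinguished from the sphere neither by their Morava modules nor by any finite subgroup.
\end{remark}

\section{Examples of the cases $n=5$ and $n=10$}

Let $n=5$ and $p=7$. Here $2p-2=12=5+7$, so $a(5,7)=1$. The argument of theorem \ref{mult} applies to the monomial $x_5x_7$, whose product with $x_9$ is non-zero. We obtain a non-zero class in $H^{13}(\G_5;E_{12})$, and an element of order $7$ in $\kappa_5$. This is the smallest height, and the smallest prime, to which corollary \ref{count}.1 applies.

Let $n=10$. Corollary \ref{count}.1 shows that $\kappa_{10}\neq0$ for
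\[
p\in\{13,17,19,23,29,31,37,41\},
\]
while $\kappa_{10}=0$ for $p\geq53$ by \cite{hms}. For $p=13$, the decompositions of $24$ into distinct odd parts at most $17$ are
\begin{gather*}
17+7,\qquad15+9,\qquad13+11,\qquad15+5+3+1,\\
13+7+3+1,\qquad11+9+3+1,\qquad11+7+5+1,\qquad9+7+5+3 .
\end{gather*}
Hence $\kappa_{10}$ contains $(\Z/13)^8$ at this prime. Among the primes $p>n+1$, only $43$ and $47$ remain undecided.

\appendix

\chapter{Results from the literature}

\begin{theorem}\label{A-alg}
Work over a field $\F$ of odd characteristic $p$, and let $G=GL_n$ with Borel subgroup $B$.
\begin{enumerate}
\item \cite[I.4.27]{jantzen} The cohomology of a vector group $\vf$ is, $GL(\vf)$-equivariantly,
\[
\Lambda\Big(\bigoplus_{r\geq0}\vf^{*(r)}\Big)\otimes\mathrm{Sym}\Big(\bigoplus_{r\geq1}\vf^{*(r)}\Big).
\]
Here $(r)$ denotes the $r$-th Frobenius twist. The exterior generators have degree $1$ and the symmetric generators have degree $2$.
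\item \cite[I.4.5, I.5.12, II.4.11]{jantzen} For a $B$-module $M$ with associated bundle $\mathcal M$ on $G/B$, there is a spectral sequence $H^a(G;H^b(G/B;\mathcal M))\Rightarrow H^{a+b}(B;M)$. Moreover $H^a(G;\F)=0$ for $a>0$.
\item We have $H^i(G/B;\Omega^j)=0$ for $i\neq j$, and
\[
\bigoplus_jH^j(G/B;\Omega^j)=\F[X_1,\ldots,X_n]/(c_1,\ldots,c_n),
\]
where the $X_i$ are the first Chern classes of the tautological line bundles. This is the iterated projective bundle formula for Hodge cohomology; see \cite[de Rham Cohomology]{stacks}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lazard]\label{A-laz}
\begin{enumerate}
\item \cite[III.2.3.3]{lazard} Let $H$ be a complete $p$-valued group of finite rank. Its graded Lie algebra $\gr H$ is a module over $\F_p[P]$, where $P$ is induced by the $p$-th power map. For the filtration defined by the valuation, the map sending the symbol of $g$ to the symbol of $g-1$ induces an isomorphism $U(\F\otimes_{\F_p[P]}\gr H)\cong\gr\F[[H]]$.
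\item \cite[V.2.4.10]{lazard} For a compact $p$-adic Lie group $H$ we have $H^*(H;\Q_p)\cong H^*(\mathrm{Lie}\,H;\Q_p)^H$.
\end{enumerate}
\end{theorem}

For $H=\G_n$, the Lie algebra is a form of $\mathfrak{gl}_n$. The group acts on it through a connected reductive algebraic group, and hence trivially on its cohomology. So $H^*(\G_n;\Q_p)$ has total dimension $2^n$.

\begin{theorem}\label{A-E}
\begin{enumerate}
\item \cite[Proposition 3.3, Theorem 4.4]{dh95} For $g=\sum_{j=0}^{n-1}a_jS^j\in\Sb_n$ with $a_j\in\W$, and with the convention $u_n=1$,
\[
g(uu_i)\equiv\sum_{j=1}^i\sigma^j(a_{i-j})\,uu_j\mod(p,\mf^2)\qquad(1\leq i\leq n).
\]
\item \cite[Chapters 4 and 6]{ravenel} For $p$ odd, a generator of $\pi_{2p-3}S^0_{(p)}\cong\Z/p$ is detected by the class $\alpha_1=[t_1]\in H^1(\G_n;E_{2p-2})$, and $p\alpha_1=0$. Modulo $\mf$, its restriction to $S_n$ is the non-zero homomorphism $1+aS+\cdots\mapsto\bar a\,u^{1-p}$, up to sign.
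\item \cite[Lemma 1.33]{bg} We have $H^0(\G_n;E_0)=\Z_p$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{A-top}
\begin{enumerate}
\item \cite{dh04}, \cite[Theorem 5.4.4]{rognes} We have $\pi_tE^\bullet=C^\bullet(\G_n;E_t)$. For $H$ open and normal in $\G_n$, the map $L_{K(n)}S^0\to E^{hH}$ is a $K(n)$-local $\G_n/H$-Galois extension. Its Amitsur complex is therefore the cobar construction $\Map((\G_n/H)^\bullet,E^{hH})$. The $K(n)$-localized colimit of these complexes is $E^\bullet$.
\item \cite[Proposition 10.10]{mathew} The $\infty$-category of $K(n)$-local spectra is the totalization of the symmetric monoidal $\infty$-categories of $K(n)$-local $E^\bullet$-modules. Its Picard spectrum is thus the connective cover of $\Tot\pic(E^\bullet)$, where $\pic$ is formed from $K(n)$-local modules.
\item \cite[Corollary 5.2.3]{ms} For $m\geq2$ there is an equivalence $\tau_{[m,2m-1]}gl_1R\simeq\tau_{[m,2m-1]}R$ which is functorial in the $\mathbb{E}_\infty$-ring $R$.
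\item \cite{may}, \cite{adams} The complex $J$-homomorphism is a map of spectra $\tau_{\geq2}ku\to\Sigma gl_1S^0$. For $p$ odd, it maps $\pi_{2p-2}ku$ onto $\pi_{2p-3}S^0_{(p)}$. Moreover $\pi_1S^0_{(p)}=\pi_{2p-2}S^0_{(p)}=0$.
\end{enumerate}
\end{theorem}

\begin{thebibliography}{99}

\bibitem{adams} J.~F. Adams, \emph{On the groups $J(X)$ IV}, Topology 5 (1966).

\bibitem{bssw} T.~Barthel, T.~Schlank, N.~Stapleton, J.~Weinstein, \emph{On Hopkins' Picard group}, preprint (2024).

\bibitem{bbghps} A.~Beaudry, I.~Bobkova, P.~Goerss, H.-W. Henn, V.-C. Pham, V.~Stojanoska, \emph{The exotic $K(2)$-local Picard group at the prime $2$}, preprint (2022).

\bibitem{bghs} A.~Beaudry, P.~Goerss, M.~Hopkins, V.~Stojanoska, \emph{Dualizing spheres for compact $p$-adic analytic groups and duality in chromatic homotopy}, Invent. Math. 229 (2022).

\bibitem{bg} I.~Bobkova, P.~Goerss, \emph{Topological resolutions in $K(2)$-local homotopy theory at the prime $2$}, J. Topol. 11 (2018).

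\bibitem{blllsz} I.~Bobkova, A.~Lachmann, A.~Li, A.~Lima, V.~Stojanoska, A.~Y. Zhang, \emph{Bounding the $K(p-1)$-local exotic Picard group at $p>3$}, arXiv:2403.15572.

\bibitem{bujard} C.~Bujard, \emph{Finite subgroups of extended Morava stabilizer groups}, thesis, Universit\'e de Strasbourg (2012).

\bibitem{cz} D.~Culver, N.~Zhang, \emph{Exotic Picard groups and chromatic vanishing via the Gross--Hopkins duality}, Topology Appl. 341 (2024).

\bibitem{dh95} E.~Devinatz, M.~Hopkins, \emph{The action of the Morava stabilizer group on the Lubin--Tate moduli space of lifts}, Amer. J. Math. 117 (1995).

\bibitem{dh04} E.~Devinatz, M.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).

\bibitem{dlh} A.~Dotto, B.~V. Le Hung, \emph{Cohomology of $p$-adic Chevalley groups}, preprint (2025).

\bibitem{fp} E.~Friedlander, B.~Parshall, \emph{Cohomology of infinitesimal and discrete groups}, Math. Ann. 273 (1986).

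\bibitem{ghmr} P.~Goerss, H.-W. Henn, M.~Mahowald, C.~Rezk, \emph{On Hopkins' Picard groups for the prime $3$ and chromatic level $2$}, J. Topol. 8 (2015).

\bibitem{hls} D.~Heard, G.~Li, X.~D. Shi, \emph{Picard groups and duality for real Morava $E$-theories}, Algebr. Geom. Topol. 21 (2021).

\bibitem{hewett} T.~Hewett, \emph{Finite subgroups of division algebras over local fields}, J. Algebra 173 (1995).

\bibitem{hms} M.~Hopkins, M.~Mahowald, H.~Sadofsky, \emph{Constructions of elements in Picard groups}, Contemp. Math. 158 (1994).

\bibitem{jantzen} J.~C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc. (2003).

\bibitem{ks} M.~B. Kang, A.~Salch, \emph{The mod $p$ cohomology of the Morava stabilizer group at large primes}, preprint (2024).

\bibitem{lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem{mathew} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

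\bibitem{ms} A.~Mathew, V.~Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).

\bibitem{may} J.~P. May, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer (1977).

\bibitem{ravenel} D.~Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press (1986).

\bibitem{rognes} J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. 192 (2008).

\bibitem{sorensen} C.~Sorensen, \emph{Hochschild cohomology and $p$-adic Lie groups}, M\"unster J. Math. 14 (2021).

\bibitem{stacks} The Stacks project authors, \emph{The Stacks project}.

\bibitem{tate} J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957).

\end{thebibliography}

\end{document}
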